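\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Density two in every codimension]{Orientable minimal surfaces with density two at infinity in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
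\begin{abstract}
We classify the connected, orientable, properly embedded minimal surfaces in \(\R^n\) whose density at infinity is two, for every \(n\). They are the complex parabola, the Hoffman--Osserman annuli, and a two-parameter family of Scherk towers in \(\R^4\).
\end{abstract}
\maketitle

\section{Introduction}

Three classical kinds of orientable minimal surfaces have the area growth of two planes. We list them up to similarity; the dot denotes the complex bilinear product. The \emph{complex parabola} is \(\{(\zeta,\zeta^2)\}\subset\C^2\). A \emph{Hoffman--Osserman annulus} \cite{HO} is the image of
\begin{equation}\label{eq:HO}
\C\setminus\{0\}\ni\zeta\longmapsto\operatorname{Re}(a\zeta+b\zeta^{-1})+c\log|\zeta|,
\end{equation}
where \(a,b\in\C^n\) are linearly independent, \(c\in\R^n\), \(a\cdot a=b\cdot b=a\cdot c=b\cdot c=0\), and \(2a\cdot b=|c|^2\). A \emph{Scherk tower} is the image of a singly periodic Scherk surface in \(\R^3\), with period along the \(z\)-axis, under \((x,y,z\cosh t,z^*\sinh t)\). Here \(t\ge0\) and \(z^*\) is the harmonic conjugate of \(z\). We show that this list is complete.

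\begin{theorem}\label{thm:main}
Let \(M\subset\R^n\) be a connected, orientable, properly embedded minimal surface without boundary, with
\[
\lim_{R\to\infty}\frac{\mathcal H^2(M\cap B_R)}{\pi R^2}=2.
\]
Then \(M\) is a complex parabola, a Hoffman--Osserman annulus, or a Scherk tower.
\end{theorem}

Nothing is assumed about the topology, curvature, stability or tangent cones of \(M\). It follows that \(M\) lies in an affine \(\R^5\), and that it is periodic and lies in an affine \(\R^4\) if its topology is infinite.

For \(n=3\) the list consists of the catenoid and the Scherk surfaces. This case was conjectured by Meeks \cite{Meeks}, proved by Meeks and Wolf \cite{MW} for surfaces with infinitely many symmetries, and recently settled by Bi \cite{Bi}. Both proofs, like Schoen's characterization of the catenoid \cite{Schoen}, depend on Alexandrov reflection, which is not available in higher codimension. For general \(n\), Edelen, Franco Reyna and Minter \cite{EFM} classified the area-minimizing surfaces of density two. See \cite{JaehoonLee,JoohoLee} for results on surfaces with two planar ends. Orientability cannot be dropped from Theorem~\ref{thm:main}: in \(\R^4\) there are a minimal M\"obius band \cite{Oliveira} and a nonorientable singly periodic surface \cite[Theorem~7.1]{KKMS} of density two. We do not treat nonorientable surfaces.

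In place of reflection we use the complex curve
\[
Z=\overline{\{(p,q)\in M\times M:\ p\ne q,\ \partial X(p)\cdot\partial X(q)=0\}}.
\]
The difference \(X(p)-X(q)\) is a branched minimal surface on \(Z\), so \(\log|X(p)-X(q)|\) is subharmonic there. In Section~\ref{sec:identity} we compute its Riesz mass off the diagonal by the Poincar\'e--Lelong formula. When the density is two the main terms cancel, and only an error caused by a cutoff remains. If this error tends to zero, then \(Z\) comes from translational symmetries of \(M\), and the classification follows. In \(\R^3\) the curve \(Z\) consists of pairs with the same normal. The construction is thus related to the sum of minimal surfaces of Rosenberg and Toubiana \cite{RT}, and to the energy on the fibers of the Gauss map in \cite[Section~5]{Bi}.

The remaining sections estimate the error. A tangent cone at infinity is a pair of planes meeting at a point, a union of four half-planes, or a double plane. The first case is immediate. In Section~\ref{sec:books} we prove uniqueness of the cone in the second case. If the oriented half-planes do not form two oriented planes, the curvature of \(M\) can grow linearly, and the error vanishes through a cancellation proved in Section~\ref{sec:tight}. Two oriented planes, distinct or not, are treated in Sections~\ref{sec:planes} and~\ref{sec:separation}. There a frequency function bounds the size of the necks of \(M\) from below.

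We do not use the main theorem of \cite{Bi}. We do adapt several of its analytic tools, and we indicate this where they appear.

\section{Density deficit and varifold limits}

Let \(\cM\) be the class of oriented surfaces satisfying the hypotheses of Theorem~\ref{thm:main}. Fix \(M\in\cM\) with \(0\in M\). Integrals over subsets of \(\R^n\) are taken with respect to the area measure \(\mu\), and \(\perp\) is the normal projection at the point of integration \(X\). We write \(A_R=B_{2R}\setminus B_R\), and \(D_r\) for a disk in \(\R^2\). Implicit constants may depend on \(M\). Put
\[
k(x,X)=\frac{|(X-x)^\perp|^2}{\pi|X-x|^4},\qquad e(x,r)=2-\frac{\mu(B_r(x))}{\pi r^2},\qquad d(x,r)=\frac1{r^4}\int_{B_r(x)}|(X-x)^\perp|^2,
\]
and \(\bar e=e+d/\pi\). We omit \(x\) when \(x=0\), and write \(k_0=k(0,\cdot)\). By the monotonicity formula, \(e(x,r)\) is the integral of \(k(x,\cdot)\) outside \(B_r(x)\). Thus \(k(p,\cdot)\mu\) is a probability measure for \(p\in M\), and
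\begin{equation}\label{eq:ebar}
-r\bar e'(r)=\frac4\pi d(r),\qquad \frac\pi2r^4\bar e(r)=\pi r^4-\int(r^2-|X|^2)_+.
\end{equation}
Since its area growth is quadratic, \(M\) is parabolic.

For \(p\in M\) and \(Y=X-p\) we have \(\Delta\log|Y|=2\pi(\delta_p+k(p,\cdot))\). If \(\ell\) is affine and \(\psi=\psi(|Y|)\) is a cutoff equal to \(1\) near \(p\), then \(\int\psi\nabla\ell\cdot\nabla\log|Y|=0\), and hence
\begin{equation}\label{eq:mean}
\ell(p)+\int\ell\,\psi\,k(p,\cdot)=-\frac1{2\pi}\int\ell\,\psi'\,\frac{|Y|^2-|Y^\perp|^2}{|Y|^3}.
\end{equation}
Let \(F\) be \(1\)-homogeneous and \(1\)-Lipschitz, and put \(\|F\|_r^2=r^{-4}\int(1-|X|^2/r^2)_+^2F^2\). The first variation formula for \((1-|X|^2/r^2)_+^2F^2X\) gives
\begin{equation}\label{eq:transport}
\bigl|r\partial_r\|F\|_r\bigr|\lesssim\sqrt{d(r)}.
\end{equation}

A \emph{book} is a cone formed by four distinct half-planes \(\R e_z+\R_+\xi_i\), where \(e_z\) and \(\xi_i\perp e_z\) are unit vectors and \(\sum\xi_i=0\). The next lemma extends \cite[Lemma~2.2]{Bi}.

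\begin{lemma}\label{lem:limits}
Let \(V\) be a varifold limit of orientable, properly embedded minimal surfaces without boundary and with density at most two at infinity. Then \(V\) is a member of \(\cM\), a sum of at most two affine planes, or a translate of a book. No member of \(\cM\) is tangent on an open set to a nonzero constant field or to a field \(X-x\).
\end{lemma}
\begin{proof}
The convergence is smooth near points of density one \cite{Allard}, and \(V\) is a cone about any point of density two. Suppose that \(V\) is a cone. Its tangent cone at a point \(x\ne0\) consists of two, three or four balanced half-planes. Three is impossible, because a generic cross section of an approximating surface would be a compact curve with three endpoints. If four occurs, then \(V\) equals this tangent cone and is a book or a double plane. Otherwise the link of \(V\) consists of at most two great circles.

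For general \(V\), all densities are therefore \(1\) or \(2\), including that at infinity. Either \(V\) is a cone about some point, or it is smooth with multiplicity one. In the latter case a nonflat component has density two at infinity and is all of \(V\). For the last assertion, the second fundamental form vanishes in the direction of such a field, and hence vanishes.
\end{proof}

For \(p\in M\) define \(r_p\) by \(e(p,r_p)=1/2\). Compactness and Lemma~\ref{lem:limits} give the following two facts, uniformly in \(\cM\). First, \(M\cap B_{cr_p}(p)\) is a graph with curvature at most \(C/r_p\), on which \(r_X\) is comparable to \(r_p\). Second,
\begin{equation}\label{eq:uniform}
\sup_{p\in M}\bar e(p,\Lambda r_p)\longrightarrow0\qquad\text{as }\Lambda\to\infty.
\end{equation}
Also \(r_p\lesssim1+|p|\). Let \(A\) be the second fundamental form, and let \(\kappa=|K|\mu/2\pi\), where \(K\) is the Gauss curvature. The Jacobi field \(X^\perp\) has normal derivative \(-A(X-X^\perp,\cdot)\). Interior estimates therefore give \(|A(p)|^2\lesssim r_p^{-4}|p|^{-2}\int_{B_{cr_p}(p)}|X^\perp|^2\) for large \(|p|\). (If \(|X^\perp(p)|\ge|p|/2\), the right side is \(\gtrsim r_p^{-2}\).) By Fubini's theorem, for large \(R\) and \(0\le a\le1\),
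\begin{equation}\label{eq:curv}
\int_{A_R}r_p^a\,d\kappa\lesssim R^2\int_{B_{3R}\setminus B_{R/2}}r_X^{a-2}\,k_0.
\end{equation}
The same holds with the two integrals restricted to \(r_p\ge r\) and \(r_X\ge cr\).

\section{A two-point identity and rigidity}\label{sec:identity}

We prove Theorem~\ref{thm:main} by induction on \(n\). It is vacuous for \(n\le2\), and from now on we assume it in dimensions less than \(n\).

\subsection{The cutoff}
Choose \(R_0\ge1\) with \(e(R_0)\le1/18\), and a smooth function \(l\) equal to \(\log|x|\) for \(|x|\ge1\). Define
\begin{equation}\label{eq:Phi}
\begin{gathered}
\Phi(x)=C_0+l(x)-\int_{|X|>R_0}\Gamma(x,X)\,k_0(X),\\
\Gamma=\log|x-X|-\tfrac12\log\bigl(|x-X|^2+|X|^2\bigr)+\tfrac92\log\bigl(1+|x|^2/|X|^2\bigr).
\end{gathered}
\end{equation}
On a minimal surface, \(\frac12\Delta\log(|Y|^2+S^2)=2(S^2+|Y^\perp|^2)(|Y|^2+S^2)^{-2}\). Since \(|x|^2+|X|^2\le3(|x-X|^2+|X|^2)\), we get \(\Delta_x\Gamma\ge2\pi\delta_X\). Thus \(\Delta\Phi\) is locally bounded on \(M\), and \(\Delta\Phi\le0\) outside \(B_{R_0}\). The area bound and \(k_0\le|X|^{-2}\) give
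\begin{equation}\label{eq:Phibounds}
|\nabla\Phi|\lesssim(1+|x|)^{-1},\qquad \Phi=\Phi_0(|x|)+O(1)\ \text{ for }|x|\ge1,\qquad \tfrac12\le R\Phi_0'(R)\le1,
\end{equation}
where the gradient is the ambient one. Take \(C_0\) so that \(\Phi\ge0\), and put
\[
\chi_L=(1-\Phi/L)_+^2,\qquad k[\chi](p)=\int\chi\,k(p,\cdot).
\]
Then \(\chi_L\) is supported in \(B_{Ce^{2L}}\), and \(\Delta\chi_L\ge-(C/L)\mathbf 1_{B_{R_0}}\).

\begin{proposition}\label{prop:criterion}
The conclusion of Theorem~\ref{thm:main} holds if
\begin{equation}\label{eq:criterion}
\liminf_{L\to\infty}\int\bigl(k[\chi_L]-\chi_L\bigr)\,d\kappa\le0.
\end{equation}
\end{proposition}

\subsection{Two reductions}
Let \(W\subset\C^n\) be the span of the values of the holomorphic form \(\partial X\). We normalize \(dd^c\) by \(dd^c\log|\zeta|=\delta_0\), so that \(\kappa=dd^c\log|\partial X/\partial\zeta|\) in a local coordinate.

\begin{lemma}\label{lem:sphere}
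Let \(\cT\) be a discrete group of translations of \(M\) such that \(M/\cT\) is a finitely punctured sphere on which \(\partial X\) is meromorphic. If \(\cT=0\), then \(M\) is a complex parabola or a Hoffman--Osserman annulus. If \(\cT\ne0\) and \(\dim W=3\), then \(M\) is a Scherk tower.
\end{lemma}
\begin{proof}
If \(\cT=0\), then \(\partial X\) has two double poles or one triple pole, since the density is two. Thus, up to a constant, \(X\) has the form \eqref{eq:HO} or \(\operatorname{Re}(a\zeta^2+b\zeta)\). Conformality gives the stated relations in the first case, and \(a\cdot a=a\cdot b=b\cdot b=0\) in the second.

If \(\cT\ne0\), the area growth shows that \(\cT\) is cyclic and that all poles are simple. With generator \(2\pi e_z\),
\[
2\partial X=\sum_j(\xi_j+in_je_z)\frac{d\zeta}{\zeta-\zeta_j},\qquad n_j\in\mathbb Z\setminus\{0\},\quad \xi_j\perp e_z,\quad|\xi_j|=|n_j|.
\]
The density is \(\frac12\sum|n_j|\), and \(\dim W=3\) requires at least four poles. So there are four, with \(n_j=(-1)^{j+1}\) and \(\sum\xi_j=0\). Write \(\xi_1+\xi_3=2c\eta\) with \(|\eta|=1\), or \(\eta=0\) if \(c=0\). Then \(\eta\) is orthogonal to the plane spanned by \(\xi_1-\xi_3\) and \(\xi_2-\xi_4\), in which we take coordinates \(x,y\). Moreover \(\partial(\eta\cdot X)=-ic\,\partial z\). Hence \((x,y,\sqrt{1-c^2}\,z)\) is conformal and has the residues of a Scherk surface. Conformality determines the cross ratio of the \(\zeta_j\) from the residues, so it is that surface.
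\end{proof}

\begin{lemma}\label{lem:radical}
The conclusion of Theorem~\ref{thm:main} holds if the bilinear product is degenerate on \(W\).
\end{lemma}
\begin{proof}
We may assume that \(v=e_1-ie_2\) belongs to \(W\) and \(v\cdot W=0\). Then \(X=(w,\hat X)\), where \(w=x_1+ix_2\) is holomorphic and nonconstant, and \(\hat X\) is conformal and harmonic. If \(\hat X(M)\) lies in a plane, then \(M\) is a complex curve in \(\C^2\). It is algebraic of degree two by its area growth \cite{Stoll}, and Lemma~\ref{lem:sphere} applies.

Suppose otherwise. A subharmonic function on \(M\) bounded by \(\log(1+|X|)+C\) has Riesz mass at most that of \(\log|X|\), which is \(2\). Hence \(w\) takes each value at most twice, and the minimal surfaces \((\eps w,\hat X)\) have density at most two. A limit \(N\) of these as \(\eps\to0\) contains \(\hat X(M)\). By Lemma~\ref{lem:limits}, \(N\in\cM\), so \(N\subset\R^{n-2}\) and \(N\) is classified by induction. The convergence has multiplicity one, so \(\hat X:M\to N\) is injective. Its image has polar complement because \(M\) is parabolic. Since \(w\) has finite valence, it extends meromorphically to \(N\). If \(N\) is a parabola or an annulus, then \(w\) is rational and Lemma~\ref{lem:sphere} applies.

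If \(N\) is a tower, then \(w_0=z+iz^*:N\to\C\) is a double cover with infinitely many branch points. An algebroid function that takes every value finitely often is algebraic \cite{Remoundos}. So \(w\) is a rational function of \(w_0\), of degree one. A finite pole would give \(M\) further ends and density greater than two. Thus \(\partial w\) is a constant multiple of \(\partial z\), contrary to \(v\in W\).
\end{proof}

\subsection{The identity}
Assume now that \(W\) is nondegenerate. The holomorphic section \(\partial X(p)\cdot\partial X(q)\) on \(M\times M\) is symmetric and vanishes on the diagonal \(\Delta_M\). Write its divisor as \(2m\Delta_M+Z\), where \(m\ge1\) and \(Z\) does not contain \(\Delta_M\). Put
\[
G(p,q)=\log\frac{|\partial X(p)\cdot\partial X(q)|}{|\partial X(p)|\,|\partial X(q)|}\le0.
\]
No form \(b\cdot\partial X\) with \(b\) in the unit sphere of \(W\) vanishes identically. By compactness of this sphere,
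\begin{equation}\label{eq:Gbound}
\sup_{q\in M}\int_{B_R}|G(p,q)|\,d\mu(p)<\infty\qquad\text{for every }R.
\end{equation}
For bounded \(p\) we have \(k(p,q)\lesssim k_0(q)+(1+|q|)^{-4}\). Hence \(U(p)=\int G(p,q)k(p,q)\,d\mu(q)\le0\) is locally integrable.

Let \(Y=X(p)-X(q)\), and let \(\Omega=dd^c\log|Y|\) off the diagonal. Then \(|\Omega|\lesssim|Y|^{-2}\), and \(\Omega\) restricts to \(k(p,\cdot)\mu\) on \(\{p\}\times M\). On each branch of \(Z\) the map \(Y\) is harmonic, and it is conformal because \(\partial Y\cdot\partial Y=-2\,\partial X(p)\cdot\partial X(q)=0\). Thus \(\Omega|_Z\ge0\). It vanishes on a branch only if \(Y\) is constant there or takes values in a plane through the origin.

\begin{lemma}
For \(\chi=\chi_L\),
\begin{equation}\label{eq:identity}
\int_Z\chi(p)\,\Omega+2(m-1)\int\chi\,d\kappa=\int U\,dd^c\chi+\int(k[\chi]-\chi)\,d\kappa.
\end{equation}
\end{lemma}
\begin{proof}
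Near the diagonal take a local coordinate and put \(t=p-q\). Then \(Y=2\operatorname{Re}(tb)\), where \(b(p,q)\) is the average of \(\partial X/\partial\zeta\) on the segment from \(q\) to \(p\). It is holomorphic, and \(b\cdot b=t^2c\) with \(c\) holomorphic. Therefore
\[
|Y|^2/|t|^2=2|b|^2+2\operatorname{Re}(c\,t^3/\bar t\,).
\]
So \(\Omega\) has the \(C^{1,1}\) potential \(\log(|Y|/|t|)\), whose restriction to the diagonal is a potential of \(\kappa\). The Poincar\'e--Lelong formula reads \(dd^cG=[Z]+2m[\Delta_M]-\kappa_p-\kappa_q\). Pair it with \(\psi\Omega\), where \(\psi\in C_c^\infty(M\times M)\). Mollifying the local potentials of \(\Omega\) justifies this and gives
\[
\int_Z\psi\,\Omega+2m\int\psi(p,p)\,d\kappa=\iint G\,dd^c\psi\wedge\Omega+\iint\psi\,(\kappa_p+\kappa_q)\wedge\Omega.
\]
By approximation we may take \(\psi=\chi(p)\eta(|q|/S)\), with \(\eta\) a nonincreasing cutoff. The terms containing derivatives of \(\eta\) are \(O(1/S)\), by \eqref{eq:Gbound}, the bound on \(\Omega\) and the area bound. As \(S\to\infty\), the last integral tends to \(\int\chi\,d\kappa+\int k[\chi]\,d\kappa\), because \(k(p,\cdot)\) has mass one.
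\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
By Lemma~\ref{lem:radical} we may assume that \(W\) is nondegenerate. Since \(U\le0\), we have \(\int U\,dd^c\chi_L\le C/L\). Hence \eqref{eq:criterion} and \eqref{eq:identity} imply \(m=1\) and \(\Omega|_Z=0\).

Suppose that \(Y\) is planar and nonconstant on a branch of \(Z\). Then \(\partial Y\) is a multiple of a fixed nonzero \(v\in W\), and \(v\cdot\partial X(p)=v\cdot\partial X(q)=0\) along the branch. This contradicts nondegeneracy. So \(Y\) is constant on each branch. Let \(\cT\) be the discrete group of translations preserving \(M\) and its orientation. We have shown that the divisor \(2\Delta_M+Z\) is twice the sum of the graphs of the elements of \(\cT\).

Fix \(0\le\chi\in C_c^\infty(M)\) with integral one. The function \(F(q)=\int\chi(p)G(p,q)\,d\mu(p)\) is bounded by \eqref{eq:Gbound}. It descends to the parabolic surface \(M/\cT\), where \(dd^cF+\kappa\) is a compactly supported measure of mass \(2\). Parabolicity gives \(\kappa(M/\cT)\le2\). By the Huber--Chern--Osserman theorem \cite{CO}, \(M/\cT\) is a finitely punctured compact surface on which \(\partial X\) is meromorphic. Its Gauss map has degree at most two and spans the nondegenerate space \(W\). Its image lies in the null quadric of \(W\), so it is an isomorphism onto a conic and \(\dim W=3\). Lemma~\ref{lem:sphere} completes the proof.
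\end{proof}

\subsection{Surfaces with few necks}

\begin{lemma}\label{lem:few}
Condition \eqref{eq:criterion} holds if, for all \(p\in M\) with \(|p|\) large,
\begin{equation}\label{eq:few}
e(p,s)\lesssim(r_p/s)^{3/2}\quad\text{for }s\le|p|,\qquad r_p\gtrsim|p|\,e(|p|/8)^{3/4}.
\end{equation}
These bounds hold if
\begin{equation}\label{eq:fast}
e(p,s)\lesssim(r_p/s)^{9/5}\qquad\text{for all }p\in M\text{ and }s>0.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:curv} and \eqref{eq:few}, \(\int_{A_R}(r_p/R)^{3/4}d\kappa\lesssim e(R/2)^{1/16}\to0\). Let \(p\in A_R\). By \eqref{eq:Phibounds},
\[
k[\chi_L](p)-\chi_L(p)\le\frac2L\int(\Phi(p)-\Phi)_+\,k(p,\cdot)\lesssim\frac1L\Bigl(\frac1R\int_0^Re(p,s)\,ds+e(p,R/2)^{2/3}\Bigr)\lesssim\frac{r_p}{LR}.
\]
The second term in parentheses comes from \(B_{R/2}\), by H\"older's inequality and \(k\lesssim R^{-2}\). Thus the \(O(L)\) dyadic annuli in \(B_{e^{3L}}\) contribute \(o(1)\) to \eqref{eq:criterion}. For \(R\ge e^{3L}\),
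\[
k[\chi_L](p)\lesssim\min\{(r_p/R)^{3/2},e^{4L}R^{-2}\}\le(r_p/R)^{3/4}e^{2L}/R,
\]
so the remaining annuli contribute \(o(1)\) as well.

Since \(M\cap B_1\) is not flat, \(e(p,|p|/2)\ge\int_{B_1}k(p,\cdot)\gtrsim|p|^{-2}\). So \eqref{eq:fast} gives \(r_p/|p|\gtrsim|p|^{-10/9}\), whereas \(e(|p|/8)^{3/4}\lesssim|p|^{-27/20}\).
\end{proof}

\section{Tangent cones with four half-planes}\label{sec:books}

Given a book, put \(z=X\cdot e_z\), \(X'=X-ze_z\), \(\rho=|X'|\) and \(\lambda=|e_z^\perp|^2\). A surface of \(\cM\) close to a book orients its half-planes. We call the oriented book \emph{split} if it is a sum of two oriented planes, and \emph{tight} otherwise. In a split book we take \(\xi_3=-\xi_1\), and for nearby books we put \(\vartheta(\bC)=|\xi_1+\xi_3|\).

Graphs over the half-planes are written \(ze_z+s\xi_i+u_i(z,s)\). Thus \(u=(u_i)\) takes values in \(\bigoplus_i\{e_z,\xi_i\}^\perp=\cN\oplus\cD\). Here \(\cN\) consists of the four projections of a single vector, and its orthogonal complement is \(\cD=\{\sum u_i=0\}\). In the lemmas of this section \(M\) is any member of \(\cM\), not necessarily through \(0\), that is close to a fixed book \(\bC_0\) as a varifold. The constants depend only on \(\bC_0\).

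\subsection{Graphs and height estimates}
The first lemma follows Simon \cite{Simon}.

\begin{lemma}\label{lem:height}
Let \(\bC\) be a book close to \(\bC_0\), and let \(H=\int_{B_4}\dist^2(X,\bC)\). Then
\[
\int_{B_3}\bigl(|X'^\perp|^2+\rho^2\lambda\bigr)\lesssim H,\qquad e(1)+\int_{B_1}\lambda\lesssim H+d(2),\qquad d(2)\lesssim H+\int_{B_2}\lambda.
\]
\end{lemma}
\begin{proof}
Fix a small \(\delta\). Let \(\sigma(z)\) be the largest \(s\in[0,1]\) with \(\int_{B_s(ze_z)}\dist^2(X,\bC)\ge\delta s^4\). As \(s\) decreases to \(\sigma(z)\), the surface \(s^{-1}(M-ze_z)\) stays close to \(\bC\). Indeed, a limit with \(\delta\to0\) is supported in the book, and its multiplicities are fixed by closeness at twice the scale. So outside the balls \(B_{\sigma(z)}(ze_z)\) the surface consists of four graphs of small slope. On them \(X'^\perp=(u-su_s)^\perp\), and \(\int(|u|^2+s^2|\nabla u|^2)\lesssim H\) by interior estimates. By Vitali's lemma, the integral of \(\rho^2\) over the doubled balls is \(O(H)\), both on \(M\) and on \(\bC\). This proves the first inequality. It also shows that the integrals of \(\rho^2g(z,\rho^2)\) over \(M\) and \(\bC\) differ by \(O(H)\), for smooth \(g\) supported in \(B_2\).

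For \(\phi=\phi(|X|)\) we have \(\dv(\phi X')=\phi(1+\lambda)+\phi'(\rho^2-X^\perp\cdot X'^\perp)/|X|\). Subtracting the first variation formulas of \(M\) and \(\bC\), we get
\[
\int\phi\lambda+\pi\int\phi'(s)s^2e(s)\,ds=O(H+d(2)).
\]
Since \(X^\perp=ze_z^\perp+X'^\perp\), the third inequality holds, and \(\int_{A_1}\lambda\lesssim H+d(2)\). Taking \(\phi\ge0\) supported in \((1,2)\) now bounds \(e(1)\). Taking \(\phi=1\) on \([0,1]\) then bounds \(\int_{B_1}\lambda\).
\end{proof}

The next lemma is a version of the iteration in \cite[Section~3.2]{Bi}. Put \(\Lambda_s(z)=\int_{B_{4s}(ze_z)}\lambda\), and let \(T_\sigma\) be the part of \(M\) near the axis cut off by the four curves \(s=\sigma\).

\begin{lemma}\label{lem:wings}
Consider four half-planes with a common axis close to \(\bC_0\), not necessarily balanced. Let \(\beta\) be small. Suppose that \(\int_{B_4}\lambda\lesssim\beta^2\), and that \(u=O(\beta)\) on compact subsets of \(B_4\) off the axis. Then the following hold for \(|z|\le2\) and \(s\le1/4\).

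\textup{(a)} The graphs extend to \(s\ge\sigma_0=\beta^{3/4}\) and cover \(M\cap\{\rho\ge2\sigma_0\}\). They satisfy \(|u|\lesssim\beta|\log\beta|\), \(|\nabla u|\lesssim\beta/s\), and
\begin{equation}\label{eq:wings}
\|u(\cdot,s)\|_{L^2(dz)}+\sqrt s\,\|\nabla u(\cdot,s)\|_{L^2(dz)}+\|u_z\|_{L^2(dz\,ds)}\lesssim\beta.
\end{equation}

\textup{(b)} Suppose that \(\Lambda_s(z)\le K\beta^2s\) for all \(s\ge s_0\), where \(s_0\ge C_K\beta\). Then the graphs extend near \(z\) to \(s\ge s_0\), with \(|\nabla u|\le C_K\beta s^{-1/2}\).

\textup{(c)} If \(M_j\to\bC_0\) and \(\beta_j\to0\), a subsequence of \(u/\beta_j\) converges off the axis to a harmonic function, again denoted by \(u\). For almost every \(z\), its trace satisfies \(u(z,0)\in\cN\) if \(\bC_0\) is tight, and \(u_1=u_3\), \(u_2=u_4\) if \(\bC_0\) is split.

\textup{(d)} If \(\sum\xi_i=0\), then for \(\sigma\ge2\sigma_0\) and \(\psi\in C^1_c(-2,2)\),
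\[
\Bigl|\sum_i\int\psi\,\partial_su_i(z,\sigma)\,dz\Bigr|\lesssim\|\psi\|_{C^1}\bigl(\beta\sqrt\sigma+\beta^2/\sigma\bigr).
\]
\end{lemma}
\begin{proof}
Suppose that \(|u|/s+|\nabla u|\) is small on a square of size \(s\) at \((z,s)\). By Lemma~\ref{lem:limits}, \(s^{-1}(M-ze_z)\) is then close to \(\bC_0\), so the graphs extend to the next dyadic scale and cover \(M\) there. The function \(u_z\) solves the linearized minimal surface system, and \(|u_z|^2\lesssim\lambda\). Interior estimates, together with the system itself for \(u_{ss}\), give
\[
|\nabla^2u(z,s)|\lesssim s^{-2}\Lambda_s(z)^{1/2}.
\]
Integrate this from \(s=1/4\). Using \(\Lambda_s\lesssim\beta^2\), or the hypothesis of (b), we obtain the pointwise bounds, and these allow the extension to continue. Using \(\int\Lambda_s\,dz\lesssim\beta^2s\) we obtain \eqref{eq:wings}.

Call \(z\) \emph{good} if \(\Lambda_s(z)\le K\beta^2s\) for all \(s\le1/4\). By the maximal inequality, the other points have measure \(O(1/K)\). Let \(z\) be good for infinitely many \(j\). Then a limit of \(\beta_j^{-1}(M_j-ze_z)\) is tangent to \(e_z\). By (b), it contains the parts \(s\ge C_K\) of the four half-planes of \(\bC_0\) translated by the vectors \(u_i(z,0)\). By Lemma~\ref{lem:limits}, it is a translate of \(\bC_0\) or a pair of disjoint planes. In the second case the convergence is smooth, so \(\bC_0\) is split. Letting \(K\to\infty\) proves (c).

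For (d), integrate \(\dv(\psi\nabla X')\) over \(T_\sigma\). The conormal measure on the boundary is \((\xi_i+\partial_su_i+O(|\nabla u|^2))\,dz\). Inside, \(|\nabla z\cdot\nabla X'|\le|e_z^\perp|\), and \(\mu(T_\sigma)\lesssim\sigma\).
\end{proof}

By \eqref{eq:wings}, the squared distance to the half-planes and \(|X'^\perp|^2\) have integrals \(O(\beta^2\sigma+\sigma_0^3)\) over \(T_\sigma\). Since \(\sigma_0^3=\beta^{9/4}\), neither concentrates on the axis at order \(\beta^2\).

\subsection{Uniqueness of the tangent cone}

\begin{lemma}\label{lem:loj}
Let \(\bC\) minimize \(H=\int_{B_1}\dist^2(X,\bC)\) among the books near \(\bC_0\), and put \(d=d(100)\). Then \(\bar e(100)\lesssim d^{4/7}\). There is \(\eps>0\) such that \(H+\bar e(100)\lesssim d\) if \(\bC_0\) is tight, or if \(\bC_0\) is split and \(H\le\eps\vartheta(\bC)^2\).
\end{lemma}
\begin{proof}
By \eqref{eq:transport} and Lemma~\ref{lem:height},
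\[
\int_{B_{16}}\dist^2(X,\bC)+\int_{B_4}\lambda+\bar e(100)\lesssim H+d.
\]
So it suffices to consider sequences \(M_j\to\bC_0\) with \(d=o(\beta^2)\), where \(\beta^2=H\).

\emph{Step 1. The limit.} The limit \(u\) in Lemma~\ref{lem:wings} has norm one on the unit disk. It is homogeneous of degree one because \(d=o(\beta^2)\). Thus \(u_i=A_iz+B_is\), and \(B\in\cD\) by (d). Every element of \(\cN z+\cD s\) arises from a variation through books: we tilt the axis, and use that \((\xi_i)\mapsto\sum\xi_i\) is a submersion. By minimality, \(B=0\) and \(A\in\cD\). If \(\bC_0\) is tight, (c) gives \(A=0\), a contradiction. If it is split, then \(A_1=A_3=-A_2=-A_4\) is nonzero and orthogonal to \(\bC_0\).

\emph{Step 2. The case \(\vartheta=\vartheta(\bC)\gg\beta\) is impossible.} Choose a linear function \(\ell\) of norm one that vanishes on \(e_z\), \(\xi_1-\xi_3\) and \(\xi_2-\xi_4\), with \(|\ell(A_1)|\gtrsim1\) and \(b=\ell(\xi_1)\gtrsim\vartheta\). Choose a good \(z_0\) with \(1/4\le|z_0|\le1/2\) and \(\ell(A_1)z_0<0\). Put \(t=\beta|\ell(A_1)z_0|/b\), so that \(\beta\ll t\ll1\). Fix a small \(\delta\). By (b), on all four graphs
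\begin{equation}\label{eq:ell}
|\ell|=b|s-t|+o(\beta)+O_\delta(\beta\sqrt s)\qquad\text{for }s\ge\max\{t/2,\ \delta|z-z_0|\}.
\end{equation}
Consider the part of \(M\cap\{|z-z_0|\le1/8\}\) cut off by the curves \(s=t+\delta|z-z_0|\). The function \(w=4+t^{-2}((z-z_0)^2-\rho^2)\) is superharmonic on \(M\), and \(w\ge1+(z-z_0)^2/2t^2\) on this part. On the four curves, \eqref{eq:ell} gives \(|\ell|\le C\delta\beta w\). The same holds where \(|z-z_0|=1/8\), since \(|\ell|\lesssim\vartheta\lesssim\beta/t\) by the mean value inequality. By the maximum principle, \(|\ell|\le4C\delta\beta\) at \((z_0,t/2)\). For small \(\delta\) this contradicts \eqref{eq:ell}.

\emph{Step 3. The exponent \(4/7\).} If \(d\ge\beta^{7/2}\), then \(\bar e(100)\lesssim\beta^2\le d^{4/7}\). Suppose that \(d\le\beta^{7/2}\), and choose \(z_0\in[1/4,1/2]\) with \(\pm z_0\) good. At scale \(\beta\) about \(\pm z_0e_z\), the surfaces converge to two disjoint planes. So \(M\cap\partial B_{z_0}\) consists of two closed curves, along which \(r_p\ge2c\beta\) for some small \(c>0\).

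Move this link through the spheres \(\partial B_r\), \(1/8\le r\le1\), along the gradient of \(|X|\). As long as \(r_p\ge c\beta\) on the link, \(|X^\perp|^2\) is bounded there by \(C\beta^{-2}\) times its integral over a ball of radius \(c\beta\). Hence the spheres are transverse to \(M\), and the radial projection of the link moves by \(O(\sqrt{d/\beta})=o(\beta)\). At scale \(\beta\), the surface near the link therefore converges smoothly to the cylinder over the original link. Thus the bound \(r_p\ge c\beta\) is never lost.

It follows that \(M\cap(B_1\setminus B_{1/8})\) has two components, each close to a plane with multiplicity one. They are smooth graphs by Allard's theorem. Over the best approximating planes, the graph functions have squared \(W^{1,2}\) norm \(O(d)\) on a smaller annulus. This follows as in Step~1, because a harmonic function of degree one on an annulus is linear. Comparing the integrals of a radial test function over the graphs and the planes gives \(e(1)\lesssim d\).
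\end{proof}

\begin{proposition}\label{prop:unique}
Suppose that a tangent cone of \(M\) at infinity is a book \(\bC\).

\textup{(a)} We have \(s^{-1}(M-p)\to\bC\) as \(s/r_p\to\infty\), uniformly in \(p\in M\).

\textup{(b)} If \(\bC\) is tight, there is \(\gamma>0\) such that, for \(p\in M\) and \(R\ge r_p\),
\begin{equation}\label{eq:beta}
\beta(p,R)^2:=\int_{B_R(p)}\bigl(R^{-4}\dist^2(X,p+\bC)+R^{-2}\lambda\bigr)\lesssim(r_p/R)^{2\gamma}.
\end{equation}

\textup{(c)} If \(\bC\) is split, there are no \(R_j\to\infty\) and books \(\bC_j\to\bC\) with \(\|\dist(\cdot,\bC_j)\|_{R_j}^2+\bar e(R_j)=o(\vartheta(\bC_j)^2)\).
\end{proposition}
\begin{proof}
Consider an interval of radii on which the rescalings of \(M\) about a point lie in the neighborhood of \(\bC\) given by Lemma~\ref{lem:loj}. By \eqref{eq:ebar} and \(d\gtrsim\bar e^{7/4}\),
\[
\int\sqrt d\,\frac{dr}r\lesssim\int\bar e^{-7/8}|\bar e'|\,dr\lesssim\max\bar e^{1/8}.
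\]
By \eqref{eq:transport}, this bounds the variation of every \(\|F\|_r\), and these numbers determine a cone. So once \(\bar e\) is small, the rescalings cannot pass, in either direction, between a very small neighborhood of \(\bC\) and the boundary of a given one. This proves that \(\bC\) is the only tangent cone at infinity. With \eqref{eq:uniform} it then proves (a).

On an interval where \(\bar e\lesssim d\), the function \(\bar e\) decays like a power of \(r\), and \(\int\sqrt d\,dr/r\lesssim\max\bar e^{1/2}\). In case (b) this holds for all \(r\ge\Lambda r_p\). Hence \(\bC\) is within \(C\bar e(p,R)^{1/2}\) of the best book at scale \(R\), and \eqref{eq:beta} follows from Lemma~\ref{lem:height}.

In case (c) it holds as long as \(\|\dist(\cdot,\bC_j)\|_r\) is a small multiple of \(\vartheta(\bC_j)\). By continuity this quantity remains \(o(\vartheta(\bC_j))\) for all \(r\ge R_j\). This contradicts \(\vartheta(\bC)=0\).
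\end{proof}

\section{Asymptotics at a tight book}\label{sec:tight}

\begin{theorem}\label{thm:tight}
If a tangent cone of \(M\) at infinity is a tight book \(\bC\), then \eqref{eq:criterion} holds.
\end{theorem}

\subsection{The sharp rate of decay}
The harmonic approximation and the axial vector field below are modeled on \cite[Sections~3.4 and~4.2]{Bi}. In the setting of Lemma~\ref{lem:wings}, put \(u=0\) for \(s<\sigma_0\). Let \(\tilde u\) be the extension of \(u\) to \(s<0\) whose \(\cN\)-component is even and whose \(\cD\)-component is odd.

\begin{lemma}\label{lem:harmonic}
Suppose that a surface in \(\cM\) is close to the tight book \(\bC\), with \(\int_{B_4}(\dist^2(X,\bC)+\lambda)\le\beta^2\) and \(\beta\) small. Then \(\tilde u\) is within \(C\beta^{81/80}\) of a harmonic function in \(L^2(D_1)\).
\end{lemma}
\begin{proof}
We first claim that some point is within \(C(\int_{B_4}\lambda)^{1/2}\) of the four tangent lines to the section \(z=0\) at \(s=1\). Suppose that this fails along a sequence. Move the point minimizing the largest of the four distances to the origin. Apply Lemma~\ref{lem:wings} to the half-planes parallel to the four lines, with this distance in place of \(\beta\). The limit is constant, and it lies in \(\cN\) by (c). So a translation reduces the distance, a contradiction.

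Apply the claim at scale \(\sigma=\beta^{1/4}\) about each point \(ze_z\). The \(\cD\)-component of \((u-\sigma u_s)(z,\sigma)\) is then \(O(\Lambda_\sigma(z)^{1/2}+\beta^2|\log\beta|/\sigma)\). By \eqref{eq:wings}, the \(\cD\)-component of \(u(\cdot,\sigma)\) has \(L^2\) norm \(O(\beta\sqrt\sigma)\).

Let \(\hat u\) be obtained by reflecting \(u(z,\sigma+s)\) in the same way. Then \(\|\hat u-\tilde u\|_{L^2}\lesssim\beta^{9/8}\). The minimal surface system reads \(\Delta u=\dv O(|\nabla u|^3)\). Together with the bound just proved and Lemma~\ref{lem:wings}(d), it gives \(|\int\hat u\Delta\phi|\lesssim\beta^{9/8}\|\phi\|_{C^2}\). By \eqref{eq:wings}, the mollification of \(\hat u\) at scale \(\eps\) is within \(C\beta\sqrt\eps\) of \(\hat u\) in \(L^2\). Its Laplacian is \(O(\beta^{9/8}\eps^{-4})\). Take \(\eps=\beta^{1/40}\).
\end{proof}

\begin{proposition}\label{prop:sharp}
Estimate \eqref{eq:beta} holds with \(\gamma=1/2\), and \(e(p,s)\lesssim r_p/s\). There are \(c\ge0\) and \(\delta>0\) such that, for \(\phi\in C^1_c(B_1)\),
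\begin{equation}\label{eq:sharp}
\int_{B_R}\bigl(|X'^\perp|^2+\rho^2\lambda\bigr)\lesssim R^{3-2\delta},\qquad \frac1R\int\phi(X/R)\lambda=c\int\phi(ze_z)\,dz+O\bigl(R^{-\delta}\|\phi\|_{C^1}\bigr).
\end{equation}
If \(c>0\), then \(\inf r_p>0\). If \(c=0\), then \eqref{eq:fast} holds.
\end{proposition}
\begin{proof}
Normalize \(p=0\) and \(r_p=1\); the constants below do not depend on \(p\). Suppose that \(\beta(R)\lesssim R^{-\gamma}\), with \(\gamma'=81\gamma/80<1\). Let \(E(R)\) be \(R^{-2}\) times the distance in \(L^2(D_R)\) from \(\tilde u\) to the affine functions. Lemma~\ref{lem:harmonic} gives \(E(\theta R)\le C\theta E(R)+C_\theta R^{-\gamma'}\). Iterating inward from infinity, we get \(E(R)\lesssim R^{-\gamma'}\). The slopes of the best affine functions tend to zero, so they are \(O(R^{-\gamma'})\). Summing outward, their values at \(0\) are \(O(R^{1-\gamma'})\). With Lemma~\ref{lem:height} we obtain
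\begin{equation}\label{eq:improved}
\int_{B_R}\bigl(\dist^2(X,\bC)+|X'^\perp|^2+\rho^2\lambda\bigr)\lesssim R^{4-2\gamma'}.
\end{equation}

For \(\psi=\psi(z)\) we have \(\dv(\psi e_z-\psi'X')=-2\psi'\lambda+\psi''e_z^\perp\cdot X'^\perp\). On \(R^{-1}M\), multiply this field by a cutoff \(\eta(\rho)\) equal to \(1\) near \(0\), and take \(\psi\) with compact support. The terms containing \(\eta'\) are quadratic in the graph functions, because \(\int\psi'=0\). Hence \(\int\eta\psi'\lambda=O(R^{-\gamma-\gamma'})\) on \(R^{-1}M\). Fix \(\phi_0\) with \(\int\phi_0=1\), and put \(c(R)=R^{-1}\int\eta(\rho/R)\phi_0(z/R)\lambda\). It follows that
\[
\frac1R\int\eta(\rho/R)\phi(z/R)\lambda=c(R)\int\phi+O\bigl(R^{1-\gamma-\gamma'}\|\phi\|_{C^1}\bigr),\qquad|c(2R)-c(R)|\lesssim R^{1-\gamma-\gamma'}.
\]
In particular, \(\beta(R)^2\lesssim|c(R)|/R+R^{-\gamma-\gamma'}\).

We can avoid \(\gamma+\gamma'=1\) by decreasing \(\gamma\) slightly. Then \(\gamma\) may be replaced by \(\min\{1/2,(\gamma+\gamma')/2\}\). After finitely many steps \(\gamma=1/2\), and then \(c(R)\) converges at a power rate to a bounded limit. In the original units this limit is \(c=\lim(2R)^{-1}\int_{B_R}\lambda\). It does not depend on \(p\), and \(c\lesssim r_p\). This gives \eqref{eq:sharp}. If \(c=0\), then \(|c(R)|\lesssim R^{1-\gamma-\gamma'}\), and the iteration continues to \(\gamma=9/10\). Finally, \(e(p,R)\lesssim\beta(p,4R)^2\) by Lemma~\ref{lem:height}.
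\end{proof}

\subsection{Cancellation of the cutoff error}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
By Lemma~\ref{lem:few} we may assume \(c>0\). Then \eqref{eq:curv} gives
\begin{equation}\label{eq:linear}
\kappa(A_R)\lesssim\int_{A_R}r_p\,d\kappa\lesssim R,\qquad\int_{A_R\cap\{r_p\ge\log^2R\}}r_p\,d\kappa\lesssim\frac R{\log^2R}.
\end{equation}
Since \(k[\chi_L](p)\lesssim e^{4L}|p|^{-2}\) for \(|p|\ge e^{3L}\), these points contribute \(o(1)\) to \eqref{eq:criterion}. For the others, Taylor's formula gives
\[
k[\chi_L](p)-\chi_L(p)\le\frac2L\Bigl|\int(\Phi-\Phi(p))\,k(p,\cdot)\Bigr|+\frac1{L^2}\int(\Phi-\Phi(p))^2k(p,\cdot).
\]
Write \(R=|p|\). We show that the second integral is \(O(r_p/R)\). We also show that the first is \(O(r_pR^{-1}\log R)\), and that it is \(o(1/R)\) when \(r_p\le\log^2R\). By \eqref{eq:linear}, the sum over the \(O(L)\) dyadic annuli is then \(o(1)\).

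\emph{Step 1. Bounds.} Applying \eqref{eq:beta} at \(p\) and at \(0\) shows that \(\rho(p)^2\lesssim r_pR\). Hence, for \(1\le S\le R/2\),
\[
\int_{B_S}k(p,\cdot)\lesssim R^{-4}\int_{B_S}\bigl(|X^\perp|^2+R^2\lambda+r_pR\bigr)\lesssim r_pS/R^2.
\]
Together with \(e(p,s)\lesssim r_p/s\) and \eqref{eq:Phibounds}, this proves the two \(O\)-bounds.

Put \(c_1=1-9e(R_0)\). Differentiate \eqref{eq:Phi}, using \(e(S)\lesssim1/S\), and \(k_0\lesssim|x|^{-2}\) on \(B_{\sqrt{|x|}}(x)\). This shows that the gradient of \(\Phi-c_1\log|x|\) is \(O(|x|^{-3/2})\). So replacing \(\Phi\) by \(c_1\log|x|\) changes the first integral by \(O(r_pR^{-3/2}\log R)\). Green's formula for \(\log|X|\) and \(\log|X-p|\) gives
\[
\int\log\frac{|X|}R\,k(p,\cdot)=\int\log\frac{|X-p|}R\,k_0=:J(p).
\]
It remains to show that \(RJ(p)\to0\) when \(r_p\le\log^2R\). In that case \(\rho(p)\lesssim\sqrt R\log R\).

\emph{Step 2. The region near the origin.} Let \(\psi\) be a radial cutoff at scale \(\theta R\). Expanding the logarithm,
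\[
R\int\psi\log\frac{|X-p|}R\,k_0=-\frac pR\cdot\int\psi Xk_0+O(\theta).
\]
The integral on the right is \(O(\log R)\), so only its \(z\)-component matters. By \eqref{eq:mean} and \(\int\dv(\psi e_z)=0\),
\[
2\pi\int\psi zk_0=\int\psi'\Bigl(\frac{z|X^\perp|^2}{|X|^3}-\frac{X^\perp\cdot e_z^\perp}{|X|}\Bigr).
\]
Substitute \(X^\perp=ze_z^\perp+X'^\perp\). The only term without \(X'^\perp\) is \(-\psi'z\rho^2\lambda/|X|^3\). Hence the integral tends to zero by \eqref{eq:sharp}.

\emph{Step 3. The remaining region.} By \eqref{eq:sharp}, the measures \(Rk_0\mu\), pushed forward by \(X\mapsto X/R\), converge away from \(0\) to \(c\,dz/\pi z^2\) on the axis. The convergence has a power rate against \(C^1\) functions. This rate and \(k_0\lesssim R^{-2}\) allow us to pass to the limit at the logarithmic singularity, and \(e(S)\lesssim1/S\) controls the tail. Letting \(R\to\infty\) and then \(\theta\to0\),
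\[
RJ(p)\longrightarrow\frac c\pi\int_0^\infty\frac{\log|1-z^2|}{z^2}\,dz=-\frac{2c}\pi\operatorname{p.v.}\int_0^\infty\frac{dz}{1-z^2}=0.\qedhere
\]
\end{proof}

\section{Convergence near a pair of planes}\label{sec:planes}

In this section and the next we assume one of the following.
\begin{itemize}
\item[(I)] All tangent cones of \(M\) at infinity are double planes.
\item[(II)] The tangent cone of \(M\) at infinity is a split book \(\bC\).
\end{itemize}
A \emph{reference cone} \(\bP\) is a double plane in case (I), and a split book near \(\bC\) in case (II). Let \(h\) be the projection onto the orthogonal complement of its span. Put
\[
H(r)=\frac2{\pi r^4}\int_{B_r}\dist^2(X,\bP),\qquad I(r)=\frac{\bar e(r)}{H(r)}.
\]
The ratio \(I\) plays the role of one minus Almgren's frequency; compare its use at infinity in \cite{EFM}.

A sequence of translates and dilates \(M_j\) of \(M\), with reference cones \(\bP_j\) and numbers \(\beta=\beta_j\to0\), is \emph{admissible} if \(M_j\) and \(\bP_j\) have the same limit and \(H_j(1)+\bar e_j(1)\lesssim\beta^2\). By \eqref{eq:transport}, \(H_j(r)\lesssim\beta^2\) for every fixed \(r\). Since \(h\) is harmonic, \(|h|\lesssim\beta\) and \(\int|\nabla h|^2\lesssim\beta^2\) on bounded sets. A logarithmic cutoff gives
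\begin{equation}\label{eq:log}
\int_{B_s(p)}|\nabla h|^2\lesssim\beta^2/|\log s|\qquad\text{for }s\le1/2.
\end{equation}
All statements about such sequences are made on bounded sets and along subsequences.

\subsection{Approximation and small necks}
In case (I) let \(y\) be the projection onto the reference plane.

\begin{lemma}\label{lem:lip}
Fix a small \(\alpha>0\). If a surface in \(\cM\) is close enough to a double plane, there is a two-valued function on \(D_4\), with Lipschitz constant \(O(\sqrt\alpha)\) and bounded by \(C\sup_{B_5}|h|\), whose graph agrees with the surface outside a set \(E\subset D_4\). Moreover,
\[
|E|+\mu(B_5\cap y^{-1}E)\le C_\alpha\,\mu(B_5\cap\{|\nabla h|>\alpha\}).
\]
\end{lemma}
\begin{proof}
Let \(K_t\) be the set where the uncentered maximal function of the tilt excess is at most \(t\). For small \(t\), \cite[Theorem~1.11]{BDD} gives a two-valued function with the stated height bound and Lipschitz constant \(C|t\log t|^{1/2}\), whose graph agrees with the surface over \(K_t\). It also states that the area over any disk meeting \(K_t\) is at most \(5/2\) times that of the disk.

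Take \(t\) to be a large multiple of \(\alpha^2\). Each point outside \(K_t\) lies in a small disk \(D\) with excess at least \(t\), such that all larger concentric disks have excess at most \(t\). By the maximal inequality \(5D\) meets \(K_{Ct}\), so the area over \(5D\) is \(O(|D|)\). Thus the part of \(\{|\nabla h|>\alpha\}\) over \(D\) has area \(\gtrsim t|D|\). Vitali's lemma completes the proof, as in \cite[Proposition~7.2]{Bi}.
\end{proof}

An admissible sequence now has a limit \(u\). In case (I) it is the weak \(W^{1,2}_{\rm loc}\) limit of the two-valued functions divided by \(\beta\). The mean \(m\) of its two values is harmonic, because \(h\) is.

In case (II), Lemma~\ref{lem:height} shows that Lemma~\ref{lem:wings} applies. By (c), its limit is a pair of functions on the two planes. By (d), their components within the span of \(\bC\) are harmonic across the axis, and so is the mean of their \(h\)-components. We use \(y=(z,\pm s)\) as the coordinate on both planes.

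In either case \(|u|^2\) is summed over the two sheets. We write \(H\), \(\bar e\) and \(I\) also for the limits of \(H_j/\beta^2\), \(\bar e_j/\beta^2\) and their ratio. Thus \(H(r)=\frac2\pi r^{-4}\int_{D_r}|u|^2\).

The next lemma adapts \cite[Propositions~6.6 and~6.7]{Bi}.

\begin{lemma}\label{lem:band}
There are functions \(m_j\) with \(\|m_j\|_{C^2}\lesssim\beta\) such that, whenever \(\delta_j\to0\),
\[
\int_{\{r_X\le\delta_j\beta\}}|\nabla(h-m_j)|^2=o(\beta^2).
\]
In case \textup{(I)}, \(\mu(\{|\nabla h|>\alpha\})=o(\beta^2)\) for each \(\alpha>0\). If moreover \(p_j\in M_j\) and \(y(p_j)\to y_0\), then \(\beta^{-1}(M_j-y(p_j))\) converges to two horizontal planes, possibly equal, with mean height \(m(y_0)\).
\end{lemma}
\begin{proof}
With \(\psi\) as in \eqref{eq:mean}, put \(m_j(x)=-\frac1{4\pi}\int h\,\psi'(|X-x|)/|X-x|\). Then
\begin{equation}\label{eq:center}
h(p)+\int h\psi\,k(p,\cdot)=2m_j(p)+o(\beta)\qquad\text{for }p\in M_j.
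\end{equation}
If \(r_p\le\delta_j\beta\), then by \eqref{eq:uniform} all but \(o(1)\) of the mass of \(k(p,\cdot)\) lies within \(o(\beta)\) of \(p\). Hence \(h(p)-m_j(p)=o(\beta)\). Each component \(f\) of \(h-m_j\) satisfies \(|\Delta f|\lesssim\beta\). Testing with a cutoff times the truncation of \(f\) at \(\pm\eps\beta\) gives \(\int_{|f|<\eps\beta}|\nabla f|^2\lesssim\eps\beta^2\). This proves the first assertion.

By \eqref{eq:log} and interior estimates, \(\nabla h\to0\) uniformly on \(\{r_X\ge\delta_j\beta\}\) if \(\delta_j\to0\) slowly. This proves the second.

In case (I), \(|(X-p)^\perp|\lesssim\beta+|X-p||\nabla h|\), so \(e(p,\Lambda\beta)\le C\Lambda^{-2}+o(1)\). Thus the limit in the last assertion has density two at infinity. It is horizontal by \eqref{eq:log}. Its mean height is given by \eqref{eq:center}, since \(m_j/\beta\to m\).
\end{proof}

\begin{lemma}\label{lem:tube}
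In case \textup{(II)}, for small \(\sigma\) and \(0\le\psi=\psi(z)\) with compact support,
\[
\int_{T_\sigma}\psi\bigl(1-\tfrac12|\nabla h|^2\bigr)\ge4\sigma\int\psi\,dz-o(\beta^2).
\]
\end{lemma}
\begin{proof}
Take coordinates \((z,x,t)\) on the span of \(\bP_j\) with \(\xi_i=(0,\pm a,\pm b)\), so that both oriented planes project positively to the \((z,x)\)-plane. The Jacobian of the projection to either plane is at most \(1-\frac12|\nabla h|^2\). Therefore
\[
a|dz\wedge dx|+b|dz\wedge dt|\le\bigl(1-\tfrac12|\nabla h|^2\bigr)\,d\mu.
\]
A regular section \(T_\sigma\cap\{z=\text{const}\}\) is a curve with four endpoints, which satisfy \(a|x_i|+b|t_i|=\sigma\). By its orientation, \(\int|dx|\ge\sum|x_i|\). By parity, \(\int|dt|\ge\sum|t_i|-2g(z)\), where \(g(z)\) is the measure of the values of \(t\) between the endpoints that the section omits. It suffices to prove \(\int g=o(\beta^2)\).

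Let \(p\) minimize \(r=r_p\) on the section; then \(r=o(1)\). By Proposition~\ref{prop:unique}(a), outside \(B_{\Lambda r}(p)\) the section consists of four arcs nearly parallel to the \(\xi_i\). So \(g(z)\lesssim r\). We claim that \(\int_{B_r(p)}|\nabla h|^2\gtrsim r^2\) if \(g(z)>0\).

Otherwise \(r^{-1}(M_j-p)\) converges along a sequence to a limit with the split cone \(\bC\) at infinity and with \(\nabla h=0\) on \(B_1\). Suppose that the limit is in \(\cM\). Then it lies in an affine \(\R^3\), which it separates into two components. So the orientations of its four wings alternate, and \(\bC\) is tight, a contradiction. Thus it consists of two planes. They cannot meet, by the minimality of \(r\). So the convergence is smooth, and the section consists of two arcs on which \(t\) is monotone. Then \(g(z)=0\), which proves the claim.

By the claim and \eqref{eq:log}, \(r=o(\beta)\) when \(g(z)>0\). Also \(r_X\lesssim r\) on \(B_r(p)\). Apply Vitali's lemma to the intervals \((z-r,z+r)\). Then \(\int g\lesssim\sum r^2=o(\beta^2)\) by Lemma~\ref{lem:band}.
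\end{proof}

\subsection{Monotonicity of the frequency}
A dot denotes \(r\partial_r\).

\begin{proposition}\label{prop:freq}
The limit of an admissible sequence satisfies
\begin{equation}\label{eq:freq}
\bar e\le-\tfrac12\dot H\le H,\qquad-2H\dot{\bar e}\ge\dot H^2.
\end{equation}
If \(H(1)+\bar e(1)>0\), then \(H>0\) and \(I\) is nonincreasing. If in addition \(I(1/2)=I(1)=\tau\), then \(u\) is homogeneous of degree \(1-\tau\) on \(D_1\).
\end{proposition}
\begin{proof}
Let \(\mathcal E\) be the limit of \(\beta^{-2}|\nabla h|^2\mu\). In case (II), add to it the Dirichlet measures of the remaining, harmonic, components of \(u\). Since \(\Delta|h|^2=2|\nabla h|^2\), we have \(\int|u|^2\Delta\phi=2\int\phi\,d\mathcal E\) for radial \(\phi\). In particular the circular means of \(|u|^2\) increase, so \(-\dot H\le2H\). For smooth radial \(\phi\) we claim that
\begin{equation}\label{eq:area}
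\lim\beta^{-2}\Bigl(\int_{M_j}\phi-\int_{\bP_j}\phi\Bigr)=\frac12\int\phi\,d\mathcal E+\int\frac{\phi'|u|^2}{2|y|}+\int\phi\,d\varsigma
\end{equation}
with a measure \(\varsigma\ge0\). In case (I), the Jacobian of \(y\) is at most \(1-\frac12|\nabla h|^2\). By Lemmas~\ref{lem:lip} and~\ref{lem:band}, \(y\) covers the plane twice outside a set of measure \(o(\beta^2)\). This gives \eqref{eq:area}. In case (II), expand the area of the graphs outside \(T_\sigma\), use Lemma~\ref{lem:tube} inside, and let \(\sigma\to0\). Replacing \(\phi(|X|)\) by \(\phi(|z|)\) on \(T_\sigma\) costs \(O(\sigma\beta^2+\sigma_0^3)\), by \eqref{eq:wings}. Here \(\varsigma\) is the limit of the normalized excess in Lemma~\ref{lem:tube}.

Let \(\phi\to(r^2-|X|^2)_+\) and use \eqref{eq:ebar}. For almost every \(r\) we obtain
\begin{equation}\label{eq:sigma}
\frac\pi2r^4\bar e+\int(r^2-|y|^2)_+\,d\varsigma=2\int_{D_r}|u|^2-\frac r2\int_{\partial D_r}|u|^2=-\frac\pi4r^4\dot H.
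\end{equation}
This proves the first inequality in \eqref{eq:freq}. The right side of \eqref{eq:sigma} equals \(\int_{D_r}u\cdot(u-y\cdot\nabla u)\). In case (I) it is also \(\lim\beta^{-2}\int_{B_r}h\cdot X^\perp\), because \(\dv(|h|^2X)=4|h|^2-2h\cdot X^\perp\). In case (II), \(X^\perp/\beta\to u-y\cdot\nabla u\) off the axis. The Cauchy--Schwarz inequality and \eqref{eq:ebar} now give the last inequality in \eqref{eq:freq}. Therefore
\[
\dot I\le-\frac{\dot H}{H^2}\Bigl(\frac{\dot H}2+\bar e\Bigr)\le0.
\]
Suppose that \(I=\tau\) on \([1/2,1]\). If \(\tau=0\), then \(X^\perp=o(\beta)\) in \(L^2(B_1)\). If \(\tau>0\), equality holds throughout. Then \(\varsigma=0\) in \(B_1\), and in \(L^2_{\rm loc}(B_1)\)
\begin{equation}\label{eq:equality}
X^\perp=\tau h+o(\beta)\ \text{ in case (I)},\qquad X^\perp/\beta\to\tau u\ \text{ strongly in case (II)}.
\end{equation}
In every case \(y\cdot\nabla u=(1-\tau)u\).
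\end{proof}

We may move the center of an admissible sequence to bounded points within \(O(\beta)\) of the plane in case (I), or of the axis in case (II). The bound \(\bar e\lesssim\beta^2\) at the new center follows from Lemma~\ref{lem:lip} or Lemma~\ref{lem:height}. The new limit is a translate of \(u\) minus a constant, which lies in \(\cN\) in case (II).

We use Delort's lemma \cite{Delort} in the form of \cite[Lemma~6.15]{Bi}. If \(v_j\rightharpoonup v\) in \(W^{1,2}_{\rm loc}\) on a planar domain, \(A_j\to\mathrm{Id}\) uniformly, and \(\dv(A_j\nabla v_j)\ge0\), then the trace-free part of \(\nabla v_j\otimes\nabla v_j\) converges in distributions to that of \(\nabla v\otimes\nabla v\).

\begin{lemma}\label{lem:gap}
Suppose that \(I(1/2)=I(1)=\tau\). In case \textup{(I)}, the two values of \(u\) are harmonic in \(D_1\setminus\{0\}\) wherever they differ. If \(0<\tau<1\), then case \textup{(I)} holds, \(\tau=1/2\), and the two values differ everywhere in \(D_1\setminus\{0\}\).
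\end{lemma}
\begin{proof}
By homogeneity \(u\) is continuous away from \(0\). Put \(a=1-\tau\), and let \(g\) be half the difference of the \(h\)-components of the two sheets.

\emph{Step 1. Case \textup{(I)}.} Near a point where \(u_1\ne u_2\), choose a linear function \(\ell\) and a constant \(c\) with \(\ell(u_1)>c>\ell(m)\). By Lemma~\ref{lem:band}, the part of \(M_j\) where \(\ell(h)\ge c\beta\) is a single graph whose slope tends to zero uniformly. Let \(v_j=(\ell(h)/\beta-c)_+\) on its projection, and \(v_j=0\) elsewhere. Then \(v_j\rightharpoonup v=\ell(u_1)-c\). Also \(\dv(A_j\nabla v_j)\ge0\), with equality on \(\{v_j>0\}\), where \(A_j\to\mathrm{Id}\) is given by the induced metric.

By \eqref{eq:equality}, \(y\cdot\nabla v_j=a(v_j+c)\mathbf 1_{\{v_j>0\}}+o(1)\) converges strongly in \(L^2\). Delort's lemma then gives strong convergence of the angular derivative too. We can thus pass to the limit in \(\int A_j\nabla v_j\cdot\nabla(\phi v_j)=0\). Since \(v\) is positive and continuous, \(\Delta v=0\).

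\emph{Step 2. Case \textup{(II)}, with \(0<\tau<1\).} By \eqref{eq:equality} and \(ze_z^\perp=X^\perp-X'^\perp\), the measures \(\beta^{-2}\lambda\mu\) do not concentrate on the punctured axis. Integrate \(\dv(\psi(z)X')=\psi(1+\lambda)-\psi'e_z^\perp\cdot X'^\perp\) over \(T_\sigma\). The boundary term is \(\sum\int\psi(\sigma+u_i\cdot\partial_su_i+O(\sigma|\nabla u_i|^2))\,dz+o(\beta^2)\), in terms of the unnormalized graphs. Therefore, in terms of the limit,
\[
\lim_{\sigma\to0}\lim_j\beta^{-2}\Bigl(\int_{T_\sigma}\psi-4\sigma\int\psi\Bigr)=\sum_i\int\psi\,u_i\cdot\partial_su_i(z,0)\,dz=\int_{\text{axis}}\psi\,d\mathcal E.
\]
So \(\varsigma=\frac12\mathcal E\) on the punctured axis, and \(\mathcal E\) vanishes there. For each linear \(\ell\), the equation \(\Delta\ell(h)^2=2|\nabla\ell(h)|^2\) now shows that the product of \(\ell(g)\) and the jump of its normal derivative is zero on the axis. Hence \(g\) is harmonic across each half-axis on which it is nonzero.

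\emph{Step 3.} Let \(0<\tau<1\). The parts of \(u\) that are harmonic on the whole disk vanish, because \(0<a<1\). So \(g\ne0\). If \(g\) has no zeros on the circle (in case (II), on the axis), it solves \(g''+a^2g=0\) there. This forces \(a=1/2\) and a sign change of \(g\) around the circle, which is possible only in case (I).

Otherwise, move the center to such a zero \(y_0\) at the end of an arc on which \(g\ne0\). On each such arc \(g=b\sin a(\theta-\theta_0)\), so \(|u|\lesssim|y-y_0|\). Hence \(H\), now centered at \(y_0\), is bounded as \(r\to0\). By \eqref{eq:freq} and the monotonicity of \(I\), we get \(I\equiv0\). So \(u\) is homogeneous of degree one about \(y_0\), which is false for \(r^a\sin a(\theta-\theta_0)\).
\end{proof}

Let \(H^*(p,r)\) be the minimum of \(H\) over the reference cones centered at \(p\), and put \(I^*=\bar e/H^*\).

\begin{proposition}\label{prop:step}
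\textup{(a)} Let \(0<\tau'<\tau<1\) with \(\tau\ne1/2\). There is \(\eta>0\) such that, for every \(p\in M\) and every reference cone centered at \(p\), the inequalities \(\bar e(p,s)\le\eta\) and \(I(p,s)\ge\tau\) imply
\[
I(p,s/2)\ge\tau,\qquad\bar e(p,s/2)\ge4^{\tau'}\bar e(p,s).
\]

\textup{(b)} For each \(p\in M\), \(I^*(p,2^k)\) converges to some \(\tau_p\in\{0,1/2,1\}\). Every limit \(u\) at these scales, taken with the optimal reference cones and \(\beta^2=H^*+\bar e\), is nonzero and homogeneous of degree \(1-\tau_p\) on \(D_1\). In particular,
\begin{equation}\label{eq:doubling}
H^*(p,2^{k-1})\le(4^{\tau_p}+o(1))H^*(p,2^k).
\end{equation}
\end{proposition}
\begin{proof}
A sequence of counterexamples to (a) with \(\eta\to0\) is admissible with \(\beta^2=\bar e\). Its limit has \(I(1)\ge\tau\). By Proposition~\ref{prop:freq} and Lemma~\ref{lem:gap}, \(I(1/2)>\tau\). By \eqref{eq:freq}, \(-\dot{\bar e}\ge2I\bar e\ge2\tau\bar e\) on \([1/2,1]\). This is a contradiction.

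By (a), for large \(k\) the sequence \(I^*(p,2^k)\) cannot cross any such \(\tau\) upward. It is at most \(1+o(1)\) by \eqref{eq:freq}, so it converges. A limit then satisfies \(I(1/2)\le\tau_p=I(1)\), and Proposition~\ref{prop:freq} and Lemma~\ref{lem:gap} apply.
\end{proof}

Iterate (a) with \(\tau=19/20\) and \(\tau'=9/10\) until \(\bar e\) exceeds \(\eta\). By \eqref{eq:uniform}, this happens at a scale \(O(r_p)\). We obtain, with a uniform constant,
\begin{equation}\label{eq:inward}
I(p,S)\ge\tfrac{19}{20}\quad\Longrightarrow\quad\bar e(p,s)\lesssim(r_p/s)^{9/5}\ \text{ for all }s\le S.
\end{equation}

\section{Separation of the sheets and the classification}\label{sec:separation}

\begin{proposition}\label{prop:separate}
Suppose that \(\tau_0\ne1\), and let \(u\) be a limit as in Proposition~\ref{prop:step}\textup{(b)} with \(p=0\). In case \textup{(I)}, its two values differ everywhere in \(D_1\setminus\{0\}\). In case \textup{(II)}, \(u(z,0)\notin\cN\) for \(0<|z|<1\).
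\end{proposition}

The difficult case is a double plane with \(\tau_0=0\). There we must exclude four half-planes whose opening angle tends slowly to zero. We use a quantity that is conserved up to errors quadratic in \(X^\perp\).

\subsection{A conservation law near a double plane}
Regard \(y\) as a complex coordinate, so that \(\nabla y\cdot\nabla y\) measures the failure of \(y\) to be conformal on \(M\). Fix a radial bump function \(\phi\ge0\) supported in \(D_1\).

\begin{lemma}\label{lem:hopf}
Assume \textup{(I)} and \(\tau_0=0\). Let \(P_R\) minimize \(\|\dist(\cdot,P)\|_R\) among planes through \(0\), and let \(y\) be the projection onto \(P_R\). For \(R=2^k\) there are linear functions \(w=y+b_R\bar y\), with \(b_R\to0\), such that
\[
R^{-2}\int_{B_{2R}}\phi(w/R)\,\nabla y\cdot\nabla y=o(H^*(R)).
\]
\end{lemma}
\begin{proof}
For a complex-valued linear function \(w\), put \(q_w=\nabla w\cdot\nabla w\) and \(Q_w(R)=R^{-2}\int_{B_{2R}}\phi(w/R)q_w\). For large \(R\) and small \(b\), the map \(b\mapsto Q_{y+b\bar y}(R)\) is \(C^1\)-close to a fixed positive multiple of the identity. Let \(b_R\to0\) be its zero. Since \(q_w=\nabla y\cdot\nabla y+O(b_R)\), it suffices to prove \(b_R=o(H^*(R))\). With \(w=y+b_R\bar y\), put
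\[
\cS(R)=R^{-2}\int_{B_{6R}}|q_w|^2,\qquad v(R)=R^{-2}\int_{B_{7R}}\frac{|X^\perp|^2}{|X|^2}.
\]
Then \(\cS(R)\to0\). Since \(e=o(H^*)\), \eqref{eq:doubling} gives
\begin{equation}\label{eq:vsum}
\sum_{k\ge0}v(2^kR)\lesssim\sum_{k\ge0}4^{-k}e(2^{-k}R)=o(H^*(R)).
\end{equation}
Rescale so that \(R=1\). Let \(u_1,u_2\) be the values of the function in Lemma~\ref{lem:lip}, and put \(\mathfrak b=|E|+\mu(B_5\cap y^{-1}E)\).

\emph{Step 1. For each \(\eps>0\) and large \(R\), \(\mathfrak b\le\eps\cS+C_{\alpha,\eps}v\).} Let \(\nu\) be the restriction of \(\mu\) to \(B_6\cap\{|\nabla h|>\alpha/2\}\). Its mass tends to zero. For \(p\in B_5\cap\{|\nabla h|>\alpha\}\), let \(s\) be the largest radius with \(\nu(B_s(p))\ge s^2\). For each \(\eps'>0\) there is \(\eta>0\) such that
\[
\int_{B_s(p)}\frac{|X^\perp|^2}{|X|^2}\le\eta s^2\quad\Longrightarrow\quad\mu\bigl(B_{5s}(p)\cap\{|\nabla h|>\alpha\}\bigr)\le\eps's^2.
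\]
Indeed, by Lemma~\ref{lem:limits} a limit at scale \(s\) with \(\eta\to0\) is a union of half-planes. By the maximality of \(s\), and since \(\pi/2>1\), each of them has \(|\nabla h|\le\alpha/2\). Vitali's lemma now gives \(\mathfrak b\le C_\alpha(\eps'\nu(B_6)+v/\eta)\).

It remains to show \(\nu(B_6)\le C_\alpha(\cS+v)\). Let \(f\) be a smooth function of \(|h|/|X|\), equal to \(0\) below \(\alpha/200\) and to \(1\) above \(\alpha/100\). It vanishes on \(M\cap B_7\setminus B_1\). The first variation formula for \(f^2X\) gives \(\int_{B_6}f^2\le C_\alpha v\). So outside a set of area \(C_\alpha v\), both \(|h|\) and \(|X^\perp|\) are at most \(\alpha|X|/100\). There the smaller singular value of \(dh\) is at most \(\alpha/40\). Now \(|\nabla y\cdot\nabla y|\) is the difference of the squared singular values of \(dh\). Hence \(|q_w|\ge\alpha^2/6\) at such points if \(|\nabla h|>\alpha/2\).

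\emph{Step 2. The sum \(\bar u=u_1+u_2\) satisfies \(\|\bar u\|^2_{W^{1,2}(D_2)}\lesssim v+\mathfrak b\).} The flux in the minimal surface system is an odd function of the gradient. So the first variation formula gives
\[
\dv(A\nabla\bar u)=\dv\omega_0,\qquad|A-\mathrm{Id}|\lesssim|\nabla u|^2,\qquad|\omega_0|(D_4)\lesssim\mathfrak b.
\]
Since \(\bar u\) is Lipschitz, \(\|\nabla\bar u\|^2_{L^2(D_2)}\lesssim\|\bar u\|^2_{L^2(D_3)}+\mathfrak b\). Also \(\|\bar u-y\cdot\nabla\bar u\|^2_{L^2(D_4)}\lesssim v+\mathfrak b\), so \(\|\bar u\|^2_{L^2(D_3)}\lesssim\|\bar u\|^2_{L^2(D_1)}+v+\mathfrak b\).

If the assertion failed, \(\bar u/\|\bar u\|_{L^2(D_1)}\) would converge along a sequence to a nonzero harmonic function of degree one, hence to a linear function. The choice of \(P_R\) gives \(\int(1-|X|^2)_+^2\,h\otimes y=0\). On each sheet the integrand is odd in \((u_i,\nabla u_i)\). Therefore \(\int(1-|y|^2)_+^2\,\bar u\otimes y=o(\|\bar u\|_{W^{1,2}})+O(\mathfrak b)\), and the linear function is zero. This is a contradiction.

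\emph{Step 3. For some \(\theta=2^{-k_0}\) and large \(R\), \(\cS(\theta R)\le\frac12\cS(R)+Cv(R)\).} On the \(w\)-plane consider the measures
\[
\sigma=w_\#(q_w\mu),\qquad\omega=w_\#(|\nabla w|^2\mu)-4\mathcal L^2.
\]
Testing \(\Delta w=0\) with functions of \(w\) gives
\begin{equation}\label{eq:dbar}
\partial\sigma+\bar\partial\omega=0.
\end{equation}
If \(J\) is the absolute Jacobian of \(w\), then \(|\nabla w|^4=4J^2+|q_w|^2\). Hence \(|\omega|(D_3)\lesssim\cS+\mathfrak b\). On \(D_2\) we can write \(\sigma\) as the sum of an antiholomorphic function \(F\) and a Calder\'on--Zygmund transform of \(\omega\), with \(\sup_{D_1}|F|^2\lesssim\cS+\mathfrak b\). Outside \(w(E)\) we have \(|\sigma-F|\lesssim\alpha\) for large \(R\). The weak \((1,1)\) estimate therefore gives
\[
\int_{D_1\setminus w(E)}|\sigma-F|^2\lesssim\alpha(\cS+\mathfrak b).
\]
Outside \(w(E)\), \(\sigma\) is the sum of the two values of \(q_w/J\). These differ by \(O(|\nabla\bar u|)\), since \(q_w/J\) is an even function of the gradient. Moreover \(J\to1\) and \(|\nabla w|^2\to2\) in \(L^2\). Put \(w'=w-\frac18F(0)\bar w\), so that \(q_{w'}=q_w-\frac14F(0)|\nabla w|^2+O(|F(0)|^2)\). Using Step~2, we obtain
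\[
\theta^{-2}\int_{B_{6\theta}}|q_{w'}|^2\le\bigl(C\theta^2+C_\theta\alpha+o(1)\bigr)\cS+C_\theta(v+\mathfrak b).
\]

By \eqref{eq:transport}, the weighted second moments of \(M\) at scales \(\theta\) and \(1\) differ by \(O(\sqrt v)\). So \(P_\theta\) is obtained from \(P_1\) by a rotation of size \(O(\sqrt v)\). Rotating \(w'\) changes \(q_{w'}\) by \(O(\sqrt v)\). Adjusting the coefficient of \(\bar y\) to make \(Q(\theta)\) vanish then costs at most a constant times the normalized \(L^2\) norm of \(q\). Hence \(\cS(\theta)\) obeys the same bound. Choose \(\theta\), then \(\alpha\), and then \(\eps\) in Step~1.

\emph{Step 4. Conservation.} The radial function \(\phi-\theta^{-2}\phi(\cdot/\theta)\) has integral zero, so it equals \(\partial\psi\) for a smooth compactly supported \(\psi\). By \eqref{eq:dbar} and \(Q_w(1)=0\), we get \(Q_w(\theta)=O(\cS+\mathfrak b)\).

The smallest rotation from \(P_1\) to \(P_\theta\) changes \(w\) by a linear function of \(h\) of size \(O(\sqrt v)\), plus a linear function of size \(O(v)\). By oddness, \(\int\phi(w/\theta)\nabla w\cdot\nabla h=O(\|\nabla\bar u\|_{L^2}+\mathfrak b)\). So the rotation changes \(Q_w(\theta)\) by \(O(\cS+v+\mathfrak b)\). It preserves the modulus of the coefficient of \(\bar y\). Therefore
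\[
\bigl||b_{\theta R}|-|b_R|\bigr|\lesssim\cS(R)+v(R).
\]
Sum this over the scales \(\theta^{-k}R\), \(k\ge1\). Since \(b_R\to0\) and \(\cS(R)\to0\), Step~3 and \eqref{eq:vsum} give \(b_R=o(H^*(R))\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:separate}]
For \(\tau_0=1/2\) this is Lemma~\ref{lem:gap}. Let \(\tau_0=0\).

In case (II), \(u_i=A_iz+B_is\) with \(B\in\cD\). Suppose that \(A\in\cN\). Then \(u\) is a variation of \(\bP_j\) through books, so there are books \(\bC_j\) with \(\|\dist(\cdot,\bC_j)\|_{R_j}=o(\beta)\). By the optimality of \(\bP_j\) we have \(B_1+B_3\ne0\), so \(\vartheta(\bC_j)\gtrsim\beta\). Since \(\bar e(R_j)=o(\beta^2)\), this contradicts Proposition~\ref{prop:unique}(c).

In case (I), the mean of \(u\) is linear, and it vanishes by optimality. The plane \(P_R\) then differs from the optimal one by \(o(\beta)\), so it gives the same limit \(u=\pm g\). Suppose that \(g\) vanishes on a ray. By Lemma~\ref{lem:gap}, \(g\) is linear on each sector where it is nonzero, so these sectors are half-disks. Thus \(u\) depends only on one coordinate, say \(y_1\), and \(\mathcal E=\frac12\Delta|u|^2=|\partial_1u|^2\,dy\). Now
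\[
|\nabla h|^2=|e_1^\perp|^2+|e_2^\perp|^2,\qquad\operatorname{Re}(\nabla y\cdot\nabla y)=|e_2^\perp|^2-|e_1^\perp|^2.
\]
By lower semicontinuity, \(|e_1^\perp|^2\) accounts for all of \(\mathcal E\). Hence \(\beta^{-2}\operatorname{Re}\int\phi\,\nabla y\cdot\nabla y\to-\int\phi\,d\mathcal E<0\), contrary to Lemma~\ref{lem:hopf}.
\end{proof}

\subsection{The size of the necks}

\begin{theorem}\label{thm:planes}
In cases \textup{(I)} and \textup{(II)}, the bounds \eqref{eq:few} hold.
\end{theorem}
\begin{proof}
Suppose first that \(\tau_0=1\). By \eqref{eq:inward}, \(H^*(R)\lesssim R^{-9/5}\). For each fixed \(p\in M\) it follows that \(H^*(p,R)=O(R^{-9/5})\). By \eqref{eq:doubling}, \(\tau_p=1\). So \eqref{eq:inward} applies at \(p\) with arbitrarily large \(S\), and gives \eqref{eq:fast}.

Suppose now that \(\tau_0\ne1\) and that \eqref{eq:few} fails along \(p_j\to\infty\). Then \(r_{p_j}=o(|p_j|)\). Rescale by a power of two so that \(1/4\le|p_j|<1/2\), and let \(u\) and \(\beta\) be as in Proposition~\ref{prop:step}(b). The points \(p_j\) converge to a point \(y_0\ne0\) of the plane in case (I), and of the axis in case (II). Let \(\beta'\) be the sum of \(\beta\) and the distance from \(p_j\) to the plane or axis of \(\bP_j\).

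The sequence centered at \(p_j\) is admissible with normalization \(\beta'\). Its limit is continuous at the new origin. By Proposition~\ref{prop:separate} it is nonzero there; if \(\beta=o(\beta')\), it is a nonzero constant in \(\cN\). So \(r^2H(r)\) has a positive limit as \(r\to0\). By \eqref{eq:freq}, \(-\dot{\bar e}\ge2(r\partial_r\sqrt H)^2\). Integrating this over \([r,\Lambda r]\) with \(\Lambda\) large shows that \(I(r)\to1\) as \(r\to0\).

Fix \(\theta\) with \(I(\theta)>19/20\). For large \(j\), \eqref{eq:inward} gives \(\bar e(p_j,s)\lesssim(r_{p_j}/s)^{9/5}\) for \(s\le\theta\), and hence for \(s\le1\). This implies the first bound in \eqref{eq:few}. Since \(\bar e(p_j,\theta)\gtrsim\beta^2\gtrsim e(|p_j|/8)\), it implies the second as well. This contradicts the choice of \(p_j\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:criterion} it suffices to verify \eqref{eq:criterion}. If a tangent cone at infinity consists of two planes meeting only at \(0\), then its link is smooth and integrable, so it is the unique tangent cone \cite{AA}. Then \(r_p\gtrsim|p|\), and Lemma~\ref{lem:few} applies. If a tangent cone is a tight book, Theorem~\ref{thm:tight} applies. Otherwise, by Lemma~\ref{lem:limits} and Proposition~\ref{prop:unique}, we are in case (I) or (II), and we use Theorem~\ref{thm:planes} and Lemma~\ref{lem:few}.
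\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K.~Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{AA} W.~K.~Allard and F.~J.~Almgren, Jr., \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. (2) \textbf{113} (1981), 215--265.

\bibitem{Bi} Y.~Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.

\bibitem{BDD} C.~Brena, S.~Decio, and C.~De Lellis, \emph{Remarks and conjectures on stationary varifolds}, Rend. Lincei Mat. Appl. \textbf{36} (2025), 409--443; numbering as in arXiv:2503.00651.

\bibitem{CO} S.-S.~Chern and R.~Osserman, \emph{Complete minimal surfaces in euclidean \(n\)-space}, J. Analyse Math. \textbf{19} (1967), 15--34.

\bibitem{Delort} J.-M.~Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. \textbf{4} (1991), 553--586.

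\bibitem{EFM} N.~Edelen, L.~A.~Franco Reyna, and P.~Minter, \emph{Entire area-minimizing surfaces in \(\R^n\) of density two are quadratic or planar}, arXiv:2606.15795.

\bibitem{HO} D.~Hoffman and R.~Osserman, \emph{The geometry of the generalized Gauss map}, Mem. Amer. Math. Soc. \textbf{28} (1980), no.~236.

\bibitem{KKMS} M.~Karpukhin, R.~Kusner, P.~McGrath, and D.~Stern, \emph{Nonorientable minimal surfaces embedded in the round \(4\)-sphere}, arXiv:2608.23890.

\bibitem{JaehoonLee} Jaehoon Lee, \emph{Minimal surfaces in \(\R^4\) like the Lagrangian catenoid}, arXiv:2101.06836.

\bibitem{JoohoLee} Jooho Lee, \emph{Stationary integral cycles asymptotic to a pair of oriented \(n\)-planes in \(\R^{2n}\)}, arXiv:2610.37816.

\bibitem{Meeks} W.~H.~Meeks III, \emph{Geometric results in classical minimal surface theory}, Surv. Differ. Geom. \textbf{8} (2003), 269--306.

\bibitem{MW} W.~H.~Meeks III and M.~Wolf, \emph{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. \textbf{20} (2007), 441--465.

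\bibitem{Oliveira} M.~E.~G.~G.~de Oliveira, \emph{Some new examples of nonorientable minimal surfaces}, Proc. Amer. Math. Soc. \textbf{98} (1986), 629--636.

\bibitem{Remoundos} G.~R\'emoundos, \emph{Extension aux fonctions alg\'ebro\"{\i}des multiformes du th\'eor\`eme de M.~Picard et de ses g\'en\'eralisations}, M\'emor. Sci. Math. \textbf{23}, Gauthier-Villars, Paris, 1927.

\bibitem{RT} H.~Rosenberg and E.~Toubiana, \emph{Complete minimal surfaces and minimal herissons}, J. Differential Geom. \textbf{28} (1988), 115--132.

\bibitem{Schoen} R.~M.~Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem{Simon} L.~Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. \textbf{38} (1993), 585--652.

\bibitem{Stoll} W.~Stoll, \emph{The growth of the area of a transcendental analytic set. I, II}, Math. Ann. \textbf{156} (1964), 47--78, 144--170.

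\end{thebibliography}
\end{document}
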